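\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title{K\"ahler structures for holomorphic maps\\ with singular fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a compact complex manifold $X$ with a holomorphic map to a K\"ahler space is K\"ahler if and only if some class in $H^2(X,\bR)$ restricts to a K\"ahler class on every fiber. The fibers may be singular, reducible and of varying dimension. This extends Chi Li's criterion for submersions. The proof rests on a gap theorem: a compact manifold is K\"ahler if it has a Hermitian-Symplectic form whose $(2,0)$-part is smaller than a dimensional constant. As an application, we show that a Hermitian-Symplectic manifold is K\"ahler as soon as it has a meromorphic fibration with base and general fiber in Fujiki's class $\cC$. In particular, the Streets--Tian conjecture holds for threefolds of positive algebraic dimension.
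\end{abstract}

\tableofcontents

\section{Introduction and main results}

Let $X$ be a compact connected complex manifold of dimension $N$, and let $\pi:X\to B$ be a holomorphic map to a reduced complex space. We ask when $X$ is K\"ahler, without any assumption on the critical points of $\pi$. The fibers $X_b=\pi^{-1}(b)$ carry their reduced structure, and we write $X_U=\pi^{-1}(U)$.

A K\"ahler form on a complex space $Y$ is given by smooth strictly plurisubharmonic functions $\varphi_j$ on an open cover, with $\varphi_j-\varphi_k=\operatorname{Re}g_{jk}$ and $g_{jk}$ holomorphic. Its K\"ahler class in $H^2(Y,\bR)$ is the class of the locally constant cocycle $\delta(\operatorname{Im}g)$. Here $d^c=i(\db-\partial)$, and signs are fixed so that this class is $[dd^c\varphi_j]$ when $Y$ is smooth. Consider the following two conditions.

\medskip
\noindent\textbf{(Condition I)} Some $u\in H^2(X,\bR)$ restricts to a K\"ahler class on every fiber.

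\smallskip
\noindent\textbf{(Condition II)} $B$ is a K\"ahler space.

\begin{thm}\label{thm-main}
Let $\pi:X\to B$ be any holomorphic map satisfying \textbf{(Condition II)}. Then $X$ is K\"ahler if and only if \textbf{(Condition I)} holds.
\end{thm}

For submersions this is the main theorem of C.~Li \cite{Li23}, which generalized work of Blanchard \cite{Bla56} on fiber bundles and of Nakayama \cite{Nak99} on torus fibrations. The extension to maps with singular fibers is the problem posed at the end of \cite{Li23}. Nakayama treated elliptic fibrations, and J.~Chen \cite{Che26} recently gave a criterion for submersions that is local on the base. For a submersion onto $B$, (Condition II) is also necessary. In general it is not, as one sees from a projective modification of a non-projective Moishezon manifold.

The difficulty is that $u$ need not be represented by a closed $(1,1)$-form. Li produces such a form with Deligne's Hodge theory for variations of Hodge structure on $B$. We instead produce a closed form that is almost of type $(1,1)$, and show that this is enough.

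Write a real $2$-form as $Q=\omega+\sigma+\bar\sigma$, with $\omega=Q^{1,1}$ and $\sigma=Q^{2,0}$. The form is \emph{Hermitian-Symplectic} (HS) if $dQ=0$ and $\omega>0$. We call it \emph{$\eps$-positive} if $\omega>0$ and
\[
|\sigma(x,y)|\le\eps\,|x|_\omega|y|_\omega\qquad\text{for all }(1,0)\text{-vectors }x,y,
\]
and \emph{$\eps$-K\"ahler} if it is also closed.

\begin{thm}\label{thm-gap}
For every $N$ there is $\eps_N>0$ such that every compact complex manifold of dimension $N$ with an $\eps_N$-K\"ahler form is K\"ahler.
\end{thm}

The constant does not depend on curvature, diameter or any derivative of $Q$. This is why the theorem is useful near singular fibers. It gives, for example, the following stability result.

\begin{cor}\label{cor-stab}
Let $Y$ be a compact analytic subset of a reduced complex space $M$, and assume that $Y$ is K\"ahler. For each $n$, all compact $n$-dimensional complex submanifolds in some neighborhood of $Y$ are K\"ahler. In particular, the smooth fibers of a proper holomorphic map near a K\"ahler fiber are K\"ahler, however singular that fiber is.
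\end{cor}

For submersions this is the theorem of Kodaira--Spencer \cite{KS60}. Bingener \cite{Bin83} proved stability in flat families when $H^2(Y,\bR)\to H^2(Y,\cO_Y)$ is onto. Stability on large regions of a smooth family is studied by Liu--Shen \cite{LS26}.

Li--Zhang \cite{LZ09} and Streets--Tian \cite{ST10} asked whether every compact HS manifold is K\"ahler. The positive answer is now called the Streets--Tian conjecture. It is known for surfaces \cite{LZ09,ST10}, in Fujiki's class $\cC$ of manifolds bimeromorphic to K\"ahler manifolds \cite{Chi14}, and for various special classes; see \cite{SV24,LiM24,CC26}. In \cite[Theorem 1.3]{Li23} it is proved for submersions with K\"ahler base and K\"ahler fibers $F$ under one of four further hypotheses: isotriviality, torus fibers, trivial monodromy on $H^2(F)$, or $H^{2,0}(F)=0$. We remove these hypotheses and allow arbitrary meromorphic maps.

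\begin{thm}\label{thm-HS}
Let $X$ be a compact connected HS manifold, and let $\pi:X\dashrightarrow B$ be a dominant meromorphic map to an irreducible compact space in class $\cC$. Assume that the fibers over some nonempty open subset of $B$ are in class $\cC$. Then $X$ is K\"ahler.
\end{thm}

Here the fibers are those of the graph, and a reducible space is in class $\cC$ if its components are. For a holomorphic map of manifolds, one smooth K\"ahler fiber is enough, by \cite{KS60}.

\begin{cor}\label{cor-alg}
A compact HS manifold of dimension $N$ and algebraic dimension at least $N-2$ is K\"ahler. In particular, so is every HS threefold with a nonconstant meromorphic function.
\end{cor}

We do not prove the Streets--Tian conjecture in general; see the problem at the end.

Section \ref{sec-prelim} collects positivity lemmas and develops the Hodge theory of $\eps$-K\"ahler forms. Section \ref{sec-main} proves Theorem \ref{thm-gap}, Theorem \ref{thm-main} and Corollary \ref{cor-stab}. Section \ref{sec-HS} proves Theorem \ref{thm-HS} and Corollary \ref{cor-alg}.

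\section{Preliminaries}\label{sec-prelim}

\subsection{Hermitian-Symplectic forms}

The $\eps$-positive forms make up a convex cone. This cone is stable under restriction to submanifolds and under adding semipositive $(1,1)$-forms.

Let $A=a+\tau+\bar\tau$ be a real $2$-form with $a=A^{1,1}\ge0$. Then
\begin{equation}\label{eq-power}
(A^k)^{k,k}=a^k+\sum_{j\ge1}\frac{k!}{j!\,j!\,(k-2j)!}\,a^{k-2j}\wedge\tau^j\wedge\bar\tau^j,
\end{equation}
and every term is weakly positive. So in dimension $p$, for a $(1,1)$-form $b\ge0$ and a $(2,0)$-form $\gamma$,
\begin{equation}\label{eq-pos}
A^p\ge a^p,\qquad b\wedge A^{p-1}\ge b\wedge a^{p-1},\qquad
\gamma\wedge\bar\gamma\wedge A^{p-2}\ge\gamma\wedge\bar\gamma\wedge a^{p-2}.
\end{equation}
We use the following known facts.

\begin{itemize}
\item[(K1)] A compact HS manifold is K\"ahler if it has dimension at most $2$ \cite{LZ09,ST10} or is in class $\cC$ \cite{Chi14}. A compact manifold with a K\"ahler current is in class $\cC$ \cite[Theorem 3.4]{DP04}. The class $\cC$ is stable under subvarieties, meromorphic images, generically finite covers and projective morphisms \cite{Fuj78}.

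\item[(K2)] On a compact K\"ahler manifold, the $(1,1)$-component of the class of an HS form is a K\"ahler class (\cite{LZ09}; see \cite[Section 4]{Li23}).

\item[(K3)] Let $\nu:W\to M$ be a projective morphism of manifolds and $Q$ an HS form on $M$. A relatively ample line bundle has a curvature form $\Theta$ that is positive on $\ker d\nu$. So $\nu^*Q+\delta\Theta$ is HS on any given relatively compact open set, for small $\delta>0$.

Suppose that $\nu$ is a composition of blow-ups of $M$ or of a compact subvariety. Then we can take $\Theta=-\theta_E$, where $\theta_E$ represents an effective exceptional divisor $E$. Off $E$ we have $-\theta_E=dd^c\chi_E$ with $\chi_E$ bounded above. For small $\delta$ we have $\nu^*\omega-\delta\theta_E\ge\nu^*\omega/2$. Hence $\nu^*Q-\delta\theta_E$ is $2\eps$-K\"ahler if $Q$ is $\eps$-K\"ahler.
\end{itemize}

\subsection{Positive currents and gluing}

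The argument of the next lemma is due to Chiose \cite{Chi16} and Popovici \cite{Pop16}.

\begin{lem}\label{lem-CP}
Let $\vartheta,\kappa$ be positive $(1,1)$-forms, not necessarily closed, on a compact connected manifold of dimension $p\ge1$. Assume that $\int a^{p-1}\wedge\kappa\le C_0\int a^p$ for all smooth $a=\vartheta+dd^c\varphi>0$. Then $\vartheta+dd^c\psi\ge\kappa/(pC_0)$ for some quasi-plurisubharmonic function $\psi$.
\end{lem}

\begin{proof}
By Lamari's duality lemma \cite[Lemme 3.3]{Lam99}, it is enough to prove
$\int\vartheta\wedge G\ge(pC_0)^{-1}\int\kappa\wedge G$
for every smooth positive definite $(p-1,p-1)$-form $G$ with $dd^cG=0$. By Tosatti--Weinkove \cite{TW10}, there are $a=\vartheta+dd^c\varphi>0$ and a constant $c>0$ with $a^p=c\,\kappa\wedge G$. In an $a$-orthonormal frame one checks that
$(a\wedge G)(a^{p-1}\wedge\kappa)\ge\frac1p\,a^p\,(\kappa\wedge G)$.
The Cauchy--Schwarz inequality then gives
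\[
\int a\wedge G\int a^{p-1}\wedge\kappa\ \ge\ \frac cp\Big(\int\kappa\wedge G\Big)^2=\frac1p\int a^p\int\kappa\wedge G .
\]
Since $\int a\wedge G=\int\vartheta\wedge G$, the lemma follows.
\end{proof}

Let $\vartheta$ be a smooth real $(1,1)$-form on a compact Hermitian manifold $(M,\omega)$. We say that $\vartheta$ is \emph{big on} an irreducible subvariety $Z$ if, on some smooth dense Zariski open subset of $Z$, there is a smooth function $\psi$ bounded above with $\vartheta+dd^c\psi\ge\delta\omega$ for some $\delta>0$. The next lemma is the gluing argument of Demailly--P\u aun \cite{DP04}, which does not need $\vartheta$ to be closed.

\begin{lem}\label{lem-glue}
Let $Y\subseteq M$ be a closed analytic subset. If $\vartheta$ is big on every irreducible $Z\subseteq Y$ of positive dimension, then $\vartheta+dd^c\varphi>0$ on a neighborhood of $Y$ for some smooth $\varphi$.
\end{lem}

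\begin{proof}
We use induction on $\dim Y$; finite sets are trivial. There is an analytic set $Y'\subset Y$ of smaller dimension such that $Y\setminus Y'$ is smooth and carries a function $\psi$ as above. Add to $\psi$ a small multiple of a quasi-plurisubharmonic function with logarithmic poles along $Y'$ \cite[Lemma 2.1]{DP04}. Then $\vartheta+dd^c\psi>0$ on $Y\setminus Y'$, and $\psi\to-\infty$ at $Y'$.

By induction, $\vartheta+dd^c\varphi'>0$ near the closure of an open set $V\supset Y'$. Add a constant to $\psi$ so that $\psi>\varphi'+1$ on $Y\cap\partial V$. Choose an open set $V_0$ with $Y'\subset V_0\Subset V$ and $\psi<\varphi'-1$ on $(Y\setminus Y')\cap\overline{V_0}$. Extend $\psi$ smoothly to a neighborhood of $Y\setminus V_0$ in $M$, and add a large multiple of the squared distance to $Y$. Then $\vartheta+dd^c\psi>0$ on a smaller neighborhood. Let $\varphi$ be $\varphi'$ on $V_0$, the regularized maximum of $\varphi'$ and $\psi$ on $V\setminus V_0$, and $\psi$ outside $V$. These pieces match on a thin enough neighborhood of $Y$.
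\end{proof}

\subsection{Hodge theory for \texorpdfstring{$\eps$}{epsilon}-K\"ahler forms}

Let $Q=\omega+\sigma+\bar\sigma$ be $\eps$-K\"ahler on a compact connected manifold $X$ of dimension $N\ge3$. Norms, the volume form $dV$ and the contraction $\Lambda$ refer to $\omega$, and $\|\cdot\|$ is the $L^2$-norm. Constants in $O(\cdot)$ depend only on $N$.

Let $\psi$ be a $1$-form, $a$ a $2$-form with $a^{0,2}=0$, and $b$ a $(2,1)$-form. The pointwise Hodge--Riemann relations read
\begin{align}
i\psi\wedge\bar\psi\wedge\tfrac{\omega^{N-1}}{(N-1)!}&=(|\psi^{1,0}|^2-|\psi^{0,1}|^2)\,dV,\label{HR1}\\
a\wedge\bar a\wedge\tfrac{\omega^{N-2}}{(N-2)!}&=(|a^{2,0}|^2-|a^{1,1}|^2+|\Lambda a|^2)\,dV,\label{HR2}\\
-ib\wedge\bar b\wedge\tfrac{\omega^{N-3}}{(N-3)!}&=(|b|^2-|\Lambda b|^2)\,dV.\label{HR3}
\end{align}
Moreover $b\wedge\omega^{N-2}=\frac1{N-1}\Lambda b\wedge\omega^{N-1}$. We integrate by parts only against the closed forms $Q^k=\omega^k+O(\eps)$, so no derivative of $\omega$ enters the estimates. For related results on HS threefolds, see \cite{Pap15}.

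\begin{prop}\label{prop-Hodge}
If $\eps$ is small enough in terms of $N$, every $\partial$-closed $(2,0)$-form $\tau$ can be written as $\tau=\eta+\partial\beta$, where $\eta$ is a $d$-closed $(2,0)$-form and $\beta$ is a $(1,0)$-form.
\end{prop}

\begin{proof}
We first prove three claims.

\smallskip
\emph{(a) For every $(1,0)$-form $\beta$ there is a function $h$ such that $\beta'=\beta+\partial h$ satisfies $\|d\beta'\|\le2\|\partial\beta\|$.}

The form $G=(Q^{N-1})^{N-1,N-1}$ is positive definite. The elliptic operator $h\mapsto d\partial h\wedge Q^{N-1}=\db\partial h\wedge G$ has index zero, and its kernel consists of the constants. By Stokes' theorem, its image is therefore the space of top-degree forms with integral zero. So we can arrange $d\beta'\wedge Q^{N-1}=0$, which gives $|\Lambda\db\beta'|=O(\eps)|d\beta'|$. From $\int d\beta'\wedge d\bar\beta'\wedge Q^{N-2}=0$ and \eqref{HR2} we get
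$\|\db\beta'\|^2=\|\partial\beta\|^2+O(\eps)\|d\beta'\|^2$.
This proves (a).

\smallskip
\emph{(b) A $d$-closed $(2,0)$-form $\eta=\partial\beta$ is zero.}

With $\beta'$ as in (a),
\[
0=\int d\beta'\wedge\bar\eta\wedge Q^{N-2}=(N-2)!\,\|\eta\|^2+O(\eps)\|\eta\|^2 .
\]

\smallskip
\emph{(c) If a $(2,0)$-form $\eta$ satisfies $\partial\eta=0$ and $\partial\Lambda\db\eta=0$, then $d\eta=0$.}

Put $\xi=\Lambda\db\eta$. By (a), $\xi_0=\xi+\partial h$ is $d$-closed for some $h$. So is $\psi=\xi_0-dh=\xi-\db h$, and
\[
\int i\psi\wedge\bar\psi\wedge Q^{N-1}=\int i\xi_0\wedge\bar\xi_0\wedge Q^{N-1}\ge0 .
\]
By \eqref{HR1} this gives $\|\psi\|\le2\|\xi\|$. Next,
\[
0=\int d\eta\wedge\bar\psi\wedge Q^{N-2}
=\frac1{N-1}\int\xi\wedge\bar\xi\wedge\omega^{N-1}+O(\eps)\|\db\eta\|\,\|\psi\|,
\]
because $\db\eta\wedge\partial\bar h\wedge\omega^{N-2}=0$ for reasons of type. Thus $\|\xi\|=O(\eps)\|\db\eta\|$. Finally, $\int d\eta\wedge d\bar\eta\wedge Q^{N-3}=0$ and \eqref{HR3} give
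$\|\db\eta\|^2=\|\xi\|^2+O(\eps)\|\db\eta\|^2$.
Hence $\db\eta=0$.

\smallskip
On the spaces $\cE^{p,0}$ of smooth $(p,0)$-forms, put $P=i\Lambda\db$ and $\square=\partial P+P\partial$. The operator $P$ has the same principal symbol as $\partial^*$, so $\square$ differs from the $\partial$-Laplacian by an operator of order at most one. It therefore has compact resolvent. For large $k$ we get
\[
\cE^{p,0}=\ker\square^k\oplus\operatorname{im}\square^k,
\]
with $\square$ invertible on the second summand. Since $\square$ commutes with $\partial$, both summands are subcomplexes. The second is acyclic, because a $\partial$-closed element $\tau_1$ of it equals $\partial P\square^{-1}\tau_1$. So $\tau=\eta+\partial\beta$ with $\partial\eta=0$ and $\square^k\eta=0$.

Suppose $\eta\ne0$, and let $j$ be maximal with $\square^j\eta\neq0$. By (c), $\square^j\eta$ is $d$-closed. If $j\ge1$, it is also $\partial$-exact, which contradicts (b). So $j=0$ and $d\eta=0$.
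\end{proof}

\section{Proof of main results}\label{sec-main}

\subsection{The gap theorem}

\begin{proof}[Proof of Theorem \ref{thm-gap}]
By (K1) we may assume $N\ge3$. Let $Q=\omega+\sigma+\bar\sigma$ be $\eps$-K\"ahler, with $\eps$ small in terms of $N$.

\medskip
\noindent\textbf{(Step 1: A closed $(1,1)$-form)}
Since $dQ=0$, we have $\partial\sigma=0$. Write $\sigma=\eta+\partial\beta$ as in Proposition \ref{prop-Hodge}. Then
\[
\theta=Q-\eta-\bar\eta-d(\beta+\bar\beta)
\]
is a closed real $(1,1)$-form. Let $S$ be the set of $s\ge0$ such that $\theta+s\omega+dd^c\varphi>0$ for some smooth $\varphi$. It contains all large $s$ and is open in $[0,\infty)$. We will show that $s_0=\inf S$ lies in $S$. This forces $s_0=0$, so that $\theta+dd^c\varphi$ is a K\"ahler form for some $\varphi$.

\medskip
\noindent\textbf{(Step 2: A uniform volume inequality)}
Fix $s\in S$ and an irreducible $Z\subseteq X$ of dimension $p\ge1$. Let $\nu:\tilde Z\to Z$ be a resolution by blow-ups. With the notation of (K3), put
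\[
\tilde Q=\nu^*Q-\delta\theta_E,\qquad \tilde\theta=\nu^*\theta-\delta\theta_E,\qquad\tilde\omega=\tilde Q^{1,1},\qquad\kappa=(1+s)\tilde\omega .
\]
For small $\delta>0$, the form $\tilde Q$ is $2\eps$-K\"ahler, $\tilde\omega\ge\nu^*\omega/2$, and there are positive forms $a=\tilde\theta+s\tilde\omega+dd^c\varphi$. For any such $a$, consider
\[
A=\tilde\theta+dd^c\varphi+s\tilde Q,\qquad A'=(1+s)\tilde Q-\nu^*(\eta+\bar\eta).
\]
These forms are closed and cohomologous. Their $(1,1)$-parts are $a$ and $\kappa$. The $(2,0)$-part of $A$ is $s\nu^*\sigma$, whose $\kappa$-norm is $O(\eps)$. Diagonalizing $a$ with respect to $\kappa$ in \eqref{eq-power}, we find $A^p\le a^p+O(\eps^2)(a+\kappa)^p$. By \eqref{eq-pos},
\[
\int(a+\kappa)^p\le\int(A+A')^p=2^p\int A^p\le2^p\int a^p+O(\eps^2)\int(a+\kappa)^p .
\]
For small $\eps$ the last term can be absorbed, and we obtain
\[
p\int a^{p-1}\wedge\kappa\le\int(a+\kappa)^p\le2^{p+1}\int a^p .
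\]
Note that no bound on $\eta$ or $\varphi$ was needed.

\medskip
\noindent\textbf{(Step 3: Completion of the proof)}
By Lemma \ref{lem-CP}, there is $\psi$ with $\tilde\theta+s\tilde\omega+dd^c\psi\ge2^{-p-1}\tilde\omega$. By Demailly's regularization theorem \cite{Dem92}, we can make $\psi$ smooth off a proper analytic subset, at the cost of replacing $2^{-p-1}$ by $2^{-p-2}$. Then $\psi'=\psi+(1+s)\delta\chi_E$ is bounded above, and
\[
\theta+s\omega+dd^c\psi'\ge2^{-N-3}\omega
\]
on a smooth dense Zariski open subset of $Z$. Choose $s\in S$ with $s-s_0<2^{-N-4}$. It follows that $\theta+s_0\omega$ is big on every $Z$. Lemma \ref{lem-glue}, with $Y=X$, gives $s_0\in S$.
\end{proof}

\subsection{Construction of \texorpdfstring{$\eps$}{epsilon}-K\"ahler forms}

On a singular space, smooth forms are restrictions of smooth forms in local embeddings, and positivity is tested on Zariski tangent spaces.

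\begin{lem}\label{lem-local}
Let $Y$ be a compact analytic subset of a reduced complex space $M$, and let $u\in H^2(Y,\bR)$. Assume one of the following.
\begin{enumerate}
\item[(a)] $u$ is a K\"ahler class.
\item[(b)] $M$ is a compact manifold, $Y$ is a simple normal crossing divisor, $u$ is a K\"ahler class on each component, and $u$ maps to zero in $H^2(Y,\cO_Y)$.
\end{enumerate}
Then for every $\eps>0$, some neighborhood of $Y$ carries an $\eps$-K\"ahler form whose class restricts to $u$.
\end{lem}

\begin{proof}
In both cases there are a finite cover of $Y$, smooth functions $\varphi_j$ and holomorphic functions $g_{jk}$ such that $\varphi_j-\varphi_k=\operatorname{Re}g_{jk}$ and $c=\delta(\operatorname{Im}g)$ represents $u$. In case (b), write a cocycle $c$ for $u$ as $ic=\delta g$, and split the cocycle $\operatorname{Re}g$ by a partition of unity.

After refining and shrinking, these data extend to open sets $V_j\subset M$ covering $Y$. We get smooth functions $\Phi_j$, holomorphic functions $G_{jk}$ and a locally constant cocycle $c$. In case (a) we take the $\Phi_j$ strictly plurisubharmonic. Let $\rho_j$ be a partition of unity near $Y$.

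The functions $e_{jk}=\Phi_j-\Phi_k-\operatorname{Re}G_{jk}$ vanish on $Y$. So does the smooth cocycle $c-\delta(\operatorname{Im}G)$. Using the $\rho_j$, write this cocycle as $\delta r$ with $r_{jk}|_Y=0$. The $1$-forms
\[
A_j=d^c\Phi_j+\sum_k\rho_k\,(dr_{jk}-d^ce_{jk})
\]
satisfy $A_j-A_k=d(\operatorname{Im}G_{jk}+r_{jk})$, and $\delta(\operatorname{Im}G+r)=c$. So $Q_0=dA_j$ is a closed form near $Y$ whose class restricts to $u$. Expanding gives $Q_0=\vartheta+R$, where
\[
\vartheta=\sum_k\rho_k\,dd^c\Phi_k,\qquad R=\sum_{j,k}\rho_j\,d\rho_k\wedge(dr_{jk}-d^ce_{jk}).
\]

There is a smooth $\varphi$ with $\vartheta+dd^c\varphi>0$ near $Y$. In case (a), take $\varphi=0$. In case (b), $\vartheta$ restricts on each component to a closed form in a K\"ahler class. It is therefore big on all subvarieties of $Y$, and Lemma \ref{lem-glue} applies.

After cutting off the $e_{jk}$ and $r_{jk}$, we can write $R=\sum_l(\mu_l\wedge dh_l+\mu'_l\wedge d^ch_l)$. Here $\mu_l,\mu_l'$ are smooth $1$-forms, and the $h_l$ are finitely many smooth real functions vanishing on $Y$. Put
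\[
\omega_K=\vartheta+dd^c\Big(\varphi+K\sum_l h_l^2\Big).
\]
At points of $Y$ we have $dd^ch_l^2=2\,dh_l\wedge d^ch_l$. Hence $\omega_K>0$ and $|R|_{\omega_K}=O(K^{-1/2})$ at these points. For large $K$, the closed form $\omega_K+R$ is thus $\eps/2$-positive at all points of $Y$, and so $\eps$-positive near $Y$.
\end{proof}

The patching in the next lemma is Thurston's \cite{Thu76}.

\begin{lem}\label{lem-patch}
Let $\pi:X\to B$ satisfy \textbf{(Condition II)}, and let $u\in H^2(X,\bR)$. Suppose that $\pi(X)$ is covered by open sets $U_i$ such that $u|_{X_{U_i}}$ contains an $(\eps_N/2)$-K\"ahler form $Q_i$. Then $X$ is K\"ahler.
\end{lem}

\begin{proof}
We may assume that the cover is finite. Let $Q_0$ represent $u$, and write $Q_i=Q_0+d\Gamma_i$. Let $\rho_i$ be a partition of unity for this cover and $\omega_B$ a K\"ahler form on $B$. Omitting $\pi^*$ from the notation, we have
\[
Q_0+d\Big(\sum_i\rho_i\Gamma_i\Big)+K\omega_B=\Big(\sum_i\rho_iQ_i+K\omega_B\Big)+\sum_id\rho_i\wedge\Gamma_i .
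\]
The left side is closed. The bracket on the right is $(\eps_N/2)$-positive; let $\omega_K$ be its $(1,1)$-part. The $\rho_i$ come from $B$, so $|d\rho_i|_{\omega_K}=O(K^{-1/2})$. The $|\Gamma_i|_{\omega_K}$ stay bounded on the supports of the $\rho_i$. For large $K$ the form is therefore $\eps_N$-K\"ahler, and Theorem \ref{thm-gap} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
A K\"ahler class on $X$ satisfies (Condition I). Conversely, let $u$ be as in (Condition I). Lemma \ref{lem-local}(a) gives an $(\eps_N/2)$-K\"ahler form near each fiber $X_b$. Since $H^2(X_b,\bR)=\varinjlim_{U\ni b}H^2(X_U,\bR)$, this form represents $u$ on $X_U$ for small $U$. Now apply Lemma \ref{lem-patch}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-stab}]
Lemma \ref{lem-local}(a) gives an $\eps_n$-K\"ahler form near $Y$. Restrict it to the submanifold and apply Theorem \ref{thm-gap}.
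\end{proof}

\section{An application to Hermitian-Symplectic structures}\label{sec-HS}

By an \emph{HS fibration} we mean a surjective holomorphic map $\pi:X\to B$ of compact connected manifolds, with connected fibers, such that:
\begin{itemize}
\item $X$ carries an HS form $Q$, $B$ is K\"ahler, and $\dim B$ and $n=N-\dim B$ are positive;
\item $\pi$ is a submersion over $B^\circ=B\setminus\Delta$, where $\Delta$ and $D=\pi^{-1}(\Delta)$ are simple normal crossing divisors;
\item some fiber $F$ over $B^\circ$ is K\"ahler.
\end{itemize}
Put $v=[Q]$, $\omega=Q^{1,1}$, $X^\circ=X\setminus D$ and $U^\circ=U\setminus\Delta$. We will find a class on $X$ whose restriction to each fiber is the $(1,1)$-part of $v$, and then apply Lemmas \ref{lem-local} and \ref{lem-patch}.

\subsection{The smooth fibers and their limits}

For limits in smooth families, compare the next lemma with \cite{LiM24}.

\begin{lem}\label{lem-limit}
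Let $(M,Q)$ be an HS manifold. Let $F_j$ be compact connected K\"ahler submanifolds of dimension $n$, lying in a fixed compact set, with $\int_{F_j}Q^n$ bounded. Suppose that $[F_j]\to\sum m_i[Y_i]$ as currents, where $m_i\ge1$ and the $Y_i$ are compact submanifolds. Then each $Y_i$ is K\"ahler.
\end{lem}

\begin{proof}
Put $\omega=Q^{1,1}$. By (K2), $Q|_{F_j}$ is cohomologous to $a+\tau+\bar\tau$, with $a$ K\"ahler and $\tau$ holomorphic. For every K\"ahler form $a'\in[a]$ we have $\int a'^{\,n-1}\wedge\omega=\int a'^{\,n-1}\wedge Q=\int a'^{\,n}$. Lemma \ref{lem-CP} gives a closed current $T_j\ge\omega/n$ in $[a]$. By \eqref{eq-pos} and a termwise comparison in \eqref{eq-power},
\[
\int_{F_j}T_j\wedge\omega^{n-1}\le\int_{F_j}T_j\wedge Q^{n-1}=\int_{F_j}a\wedge(a+\tau+\bar\tau)^{n-1}\le\int_{F_j}Q^n .
\]
So a subsequence of the $T_j$, viewed on $M$, converges to a closed positive current $T\ge\frac1n\,\omega\wedge\sum m_i[Y_i]$. By the Skoda--El Mir theorem and the support theorem, $\mathbf 1_{Y_i}T$ is the direct image of a closed positive $(1,1)$-current on $Y_i$. This current dominates $\omega/n$, so $Y_i$ is K\"ahler by (K1).
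\end{proof}

In an HS fibration, the set of $b\in B^\circ$ with $X_b$ K\"ahler is open by \cite{KS60} and closed by Lemma \ref{lem-limit}. So it is all of $B^\circ$. Let
\[
v|_{X_b}=\sigma_b+\alpha_b+\bar\sigma_b\qquad(b\in B^\circ)
\]
be the Hodge decomposition, with $\sigma_b$ of type $(2,0)$. By (K2), $\alpha_b$ is a K\"ahler class. The variation of Hodge structure on $H^2(X_b)$ is not yet known to be polarized, and the next result takes the place of the theorem of the fixed part.

\begin{prop}\label{prop-flat}
The classes $\alpha_b$ and $\sigma_b$ are flat for the Gauss--Manin connection.
\end{prop}

\begin{proof}
This is clear for $n=1$, so let $n\ge2$. Put $V(b)=\int_{X_b}\alpha_b^n$. We show that $-V^{1/n}$ is plurisubharmonic.

Work on a disc in $B^\circ$ with coordinate $t$, and trivialize the cohomology ring by the Gauss--Manin connection. By Griffiths transversality, $\partial_t$ maps sections of $H^{p,q}$ to sections of $H^{p,q}\oplus H^{p-1,q+1}$. So $\partial_t\alpha=x+y$ with $x\in H^{1,1}$ and $y\in H^{0,2}$. Since $v$ is constant, a comparison of types gives $\partial_t\sigma=-x$ and $\partial_t\bar\sigma=-y$. Hence
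\[
\partial_t\partial_{\bar t}\alpha=-\partial_t\partial_{\bar t}(\sigma+\bar\sigma)=\partial_t\bar y+\partial_{\bar t}y .
\]
Differentiating the identity $\int\alpha^{n-1}y=0$, we get $\int\alpha^{n-1}\partial_{\bar t}y=-(n-1)\int\alpha^{n-2}y\bar y$. Therefore
\[
\partial_t\partial_{\bar t}V=n(n-1)\int\alpha^{n-2}(x\bar x-y\bar y).
\]
Write $x=\lambda\alpha+x_0$ with $x_0$ primitive. Then $\partial_tV=n\lambda V$, and
\begin{equation}\label{eq-super}
\partial_t\partial_{\bar t}V^{1/n}=(n-1)V^{1/n-1}\int\alpha^{n-2}(x_0\bar x_0-y\bar y)\le0
\end{equation}
by the Hodge--Riemann relations. Equality holds only if $x_0=y=0$.

By \eqref{eq-pos} we have $0<V\le\int_Fv^n$. So $-V^{1/n}$ extends to a plurisubharmonic function on the compact manifold $B$, and is constant. Thus $\lambda=0$, and \eqref{eq-super} gives $x_0=y=0$. All derivatives of $\alpha$ and $\sigma$ therefore vanish.
\end{proof}

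\subsection{The singular fibers}

Let $\gamma:\bD\to B$ be a holomorphic disc with $\gamma^{-1}(\Delta)=\{0\}$. Shrink $\bD$ and substitute $t^k$ for $t$. Resolution of singularities and semistable reduction \cite{KKMS} then give a manifold $W$, a proper map $g:W\to\bD$, and a projective morphism $W\to X\times\bD$ over $\bD$. This morphism identifies $W_t$ with $X_{\gamma(t)}$ for $t\ne0$, and $W_0$ is a reduced simple normal crossing divisor. We call $W$ a \emph{test family} along $\gamma$. After shrinking, $W$ retracts onto $W_0$ and is HS by (K3). By Lemma \ref{lem-limit}, the components of $W_0$ are K\"ahler.

\begin{lem}\label{lem-vertical}
Assume Theorem \ref{thm-HS} in dimensions less than $N$. Then every irreducible $Z\subset X$ with $\pi(Z)\ne B$ is in class $\cC$.
\end{lem}

\begin{proof}
By Hironaka's flattening theorem \cite{Hir75}, there is a smooth projective modification $B'\to B$, which is an isomorphism over $B^\circ$, such that the strict transform $X'\subset X\times B'$ is flat over $B'$. Let $b'\in B'$ lie over $\Delta$. Choose a disc through $b'$ that otherwise lies in $B^\circ$. By flatness, $X'_{b'}$ is the limit of the nearby fibers over this disc. So it is the image of the central fiber of a test family. Hence all fibers of $X'\to B'$ are in class $\cC$.

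Choose an irreducible $Z'\subset X'$ mapping onto $Z$. A resolution of $Z'$ by blow-ups has dimension less than $N$. It is HS by (K3), and it maps onto a subvariety of $B'$ with fibers in class $\cC$. It is therefore K\"ahler, and $Z$ is in class $\cC$.
\end{proof}

If $Y$ is a compact reduced space in class $\cC$, then $H^k(Y)$ has a functorial mixed Hodge structure, with weights at most $k$ and nonnegative Hodge indices \cite{Del74,Fuj80}. Suppose that $Y$ has simple normal crossings and K\"ahler components. Then the Hodge filtration comes from the resolution $\tilde\Omega^\bullet_Y=\Omega_Y^\bullet/\text{torsion}$ of $\bC_Y$, and $H^k(Y,\bC)\to H^k(Y,\cO_Y)$ is onto with kernel $F^1$ \cite[Section 1]{Fri83}.

In general, $F^2H^2(Y)$ maps isomorphically onto the $(2,0)$-part of the weight two quotient of $H^2(Y)$. Given a holomorphic map $Y\to X$, let $\sigma_Y\in F^2H^2(Y)$ correspond to the $(2,0)$-component of $v|_Y$ in that quotient. Put
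\[
u_Y=v|_Y-\sigma_Y-\bar\sigma_Y\in H^2(Y,\bR).
\]
This class is functorial in $Y$. If $Y$ is a K\"ahler manifold, it is the $(1,1)$-component of $v|_Y$.

\begin{lem}\label{lem-arc}
For a test family $W$, the class $u_{W_0}$ lies in $F^1H^2(W_0)$. Viewed as a class on $W$, it restricts to $\alpha_{\gamma(t)}$ on $W_t$ for $t\neq0$.
\end{lem}

\begin{proof}
Let $\Omega^\bullet_{\log}=\Omega^\bullet_{W/\bD}(\log W_0)$, a complex of vector bundles. By Steenbrink (\cite[Section 2]{Ste76}, \cite[Chapter 11]{PS08}), $\mathcal H=R^2g_*\Omega_{\log}^\bullet$ is locally free with fiber $\mathbb H^2(W_0,\Omega^\bullet_{\log}|_{W_0})$ at $0$. Its Gauss--Manin connection is logarithmic with nilpotent residue. In particular, a horizontal section that vanishes at $0$ is zero.

We first find $c\in F^2H^2(W_0)$ that restricts to $\sigma_{\gamma(t)}$ on $W_t$. For $n=1$ take $c=0$. For $n\ge2$, Proposition \ref{prop-flat} shows that the holomorphic $2$-forms $\tau_t$ representing $\sigma_{\gamma(t)}$ define a closed holomorphic section $\tau$ of $\Omega^2_{\log}$ over $W\setminus W_0$. If $Q_W$ is an HS form on $W$, then \eqref{eq-pos} gives
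\[
\int_{W_t}\tau_t\wedge\bar\tau_t\wedge(Q_W^{1,1})^{n-2}\le\int_{W_t}\tau_t\wedge\bar\tau_t\wedge Q_W^{n-2}.
\]
By flatness, the right side does not depend on $t$. So $\tau$ extends across the smooth locus of $W_0$, and then across $W_0$ by Hartogs' theorem.

By Fatou's lemma, $\tau_0=\tau|_{W_0}$ is $L^2$ on each component of $W_0$, so it has no poles there. Hence it is a section of the subsheaf $\tilde\Omega^2_{W_0}\subset\Omega^2_{\log}|_{W_0}$. Indeed, in local coordinates with $t=z_1\cdots z_r$, both conditions say the following: the coefficient of each monomial $z^a$ can be written using $dz_i/z_i$ only for those $i\le r$ with $a_i>0$. So $\tau_0$ defines a class $c\in F^2H^2(W_0)$. The horizontal sections $[\tau]$ and $c$ of $\mathcal H$ agree at $0$, and are therefore equal.

The real class $u=v-c-\bar c$ on $W$ now restricts to $\alpha_{\gamma(t)}$ on $W_t$. So its image in $R^2g_*\cO_W$ is a torsion section. We use the argument of Du Bois--Jarraud \cite{DBJ74}. Since $H^1(W_0,\bC)\to H^1(W_0,\cO_{W_0})$ is onto, so is $R^1g_*\cO_W\to H^1(W_0,\cO_{W_0})$. Hence multiplication by $t$ is injective on $R^2g_*\cO_W$, and the image of $u$ vanishes. Thus $u|_{W_0}\in F^1\cap\overline{F^1}$, which shows that $c=\sigma_{W_0}$ and $u|_{W_0}=u_{W_0}$.
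\end{proof}

\begin{lem}\label{lem-kernel}
Let $U\subset B$ be a polydisc with $\Delta\cap U=\{t_1\cdots t_r=0\}$. If $\zeta\in H^2(X_U,\bC)$ vanishes on a fiber over $U^\circ$, then its image in $H^2(X_U,\cO_X)$ is zero.
\end{lem}

\begin{proof}
We use the unipotent local systems familiar from Beilinson's construction of nearby cycles. Let $P_m$ be the space of polynomials of degree at most $m$ in $\ell_1,\dots,\ell_r$. On $\cO_U\otimes P_m$ consider the connection $\nabla=d+\sum_j\frac{dt_j}{t_j}\frac{\partial}{\partial\ell_j}$. Its horizontal sections on $U^\circ$ form a local system $\cL_m\supset\cL_0=\bC$, whose monodromy translates the $\ell_j$ by multiples of $2\pi i$.

For any local system $\mathcal V$ of finite rank on $U^\circ\simeq(S^1)^r$, we have
\[
\varinjlim_m H^p(U^\circ,\mathcal V\otimes\cL_m)=0\qquad(p>0).
\]
To see this, filter $\mathcal V$ so as to reduce to rank one. A nontrivial character has no cohomology. For the trivial character, use the K\"unneth formula and the surjectivity of the difference operator on $\bC[\ell]$. The Leray spectral sequence now shows that $\zeta$ maps to zero in $H^2(X_{U^\circ},\pi^*\cL_m)$ for large $m$.

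This group is the hypercohomology on $X_U$ of the complex $(\Omega^\bullet_X(\log D)\otimes P_m,\pi^*\nabla)$. That is a case of Deligne's comparison theorem \cite{Del70}, and it follows from the case $m=0$ by filtering $P_m$ by degree. Projection to the term of degree zero gives a map
\[
H^2(X_{U^\circ},\pi^*\cL_m)\to H^2(X_U,\cO_X)\otimes P_m .
\]
It sends $\zeta$ to $\zeta_{\cO}\otimes1$, where $\zeta_{\cO}$ is the image of $\zeta$ in $H^2(X_U,\cO_X)$. Hence $\zeta_\cO=0$.
\end{proof}

\subsection{Cohomology of degree one}

Poincar\'e duality gives a trace map $\pi_*:R\pi_*\bR_X\to\bR_B[-2n]$. Since $\int_Fv^n>0$, the map
\[
\operatorname{tr}(x)=\pi_*(x\cup v^n)\Big/\int_Fv^n
\]
is a left inverse of $\pi^*$ over every open subset of $B$. Let $I\subset H^1(F,\bR)$ be the space of monodromy invariants.

\begin{lem}\label{lem-H1}
Every element of $I$ is the restriction of a class in $H^1(X,\bR)$.
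\end{lem}

\begin{proof}
Since $H^2(B^\circ,\bR)\to H^2(X^\circ,\bR)$ is injective, the Leray spectral sequence lifts the given element to a class $\xi\in H^1(X^\circ,\bR)$. We may assume $\operatorname{tr}\xi=0$. It remains to show that $\xi$ vanishes on the boundary of a small disc transversal to $D$ at a smooth point.

Let $W$ be a test family along the projection of this disc. Let $r_j$ be the residues of $\xi$ along the components $W^j$ of $W_0$, so that $\sum r_j[W^j]=0$ in $H^2(W,\bR)$. Put $\lambda=\min r_j$, and let $e\in H^1(\bD\setminus\{0\},\bR)$ have residue $1$. The class $\xi-\lambda g^*e$ has residues $r_j-\lambda\ge0$.

If $r_i=\lambda$, then $\sum_j(r_j-\lambda)W^j$ restricts on the K\"ahler manifold $W^i$ to an effective divisor with zero class. So $r_j=\lambda$ whenever $W^j$ meets $W^i$. As $W_0$ is connected, all $r_j$ equal $\lambda$, and $\xi-\lambda g^*e$ extends to $W$. Taking the trace for $g$, we see that $\lambda e$ extends to $\bD$. Thus $\lambda=0$, and $\xi$ extends to $W$.

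After the substitution $t\mapsto t^k$, the disc lifts to a section of $g$. So $\xi$ vanishes on $k$ times its boundary.
\end{proof}

\begin{lem}\label{lem-Poincare}
If $B$ has no nonconstant meromorphic function, then the monodromy group $\Gamma$ of $H^1(F,\bR)$ is finite.
\end{lem}

\begin{proof}
Let $q=h^{1,0}(F)$; we may assume $q>0$. By Proposition \ref{prop-flat}, the form $\int\xi\,\xi'\alpha^{n-1}$ is a flat real polarization of $H^1(X_b,\bR)$. We get a $\Gamma$-equivariant period map from the universal cover of $B^\circ$ to the Siegel disc $\mathfrak D$. The group $\Gamma\subset Sp(2q,\bR)$ is discrete, because it preserves a lattice. If the period map is constant, $\Gamma$ lies in a compact group and is finite.

Otherwise the image contains two points in different $\Gamma$-orbits. For large divisible $k$, the Poincar\'e series $\sum_{\gamma\in\Gamma}\gamma^*(h\,(dz)^k)$, with $h$ a polynomial, take arbitrary values at these two points; see \cite[Chapter 5]{Kol95}. So we can choose two such series $P_1,P_2$ whose ratio is nonconstant on the image.

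For large $k$ these series are bounded in the invariant metric of $K_{\mathfrak D}^k$. Indeed, the norm of $h\,(dz)^k$ at $z$ is $O(e^{-ck\,d(0,z)})$ for some $c>0$. Also, the number of $\gamma$ with $d(0,\gamma z)=d(\gamma^{-1}0,z)\le R$ is at most $Ce^{CR}$, uniformly in $z$, by a volume comparison. The bundle $K_{\mathfrak D}$ is the $(q+1)$-st power of the Hodge line bundle $L=\det H^{1,0}$. So $P_1,P_2$ give holomorphic sections of $L^{k(q+1)}$ on $B^\circ$ with bounded Hodge norm.

Let $U$ be a small ball around a point of $\Delta$. Since $R^1\pi_*\cO_X$ is coherent, there are smooth $\db$-closed $(0,1)$-forms $\beta_1,\dots,\beta_q$ near $\overline{X_U}$ that give a basis of $H^{0,1}(X_b)$ for general $b\in U$. Let $a\in\alpha_b$ be a K\"ahler form. The squared Hodge norm of $[\beta_j]$ is at most a constant times
\[
\int_{X_b}i\bar\beta_j\wedge\beta_j\wedge a^{n-1}\le C\int_{X_b}\omega\wedge a^{n-1}=C\int_{X_b}\alpha_b^n,
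\]
which does not depend on $b$. So $e=[\beta_1]\wedge\dots\wedge[\beta_q]$ is a nonzero bounded holomorphic section of $L^{-1}$ on $U^\circ$. The functions $P_j\,e^{k(q+1)}$ are bounded and extend holomorphically to $U$. Hence $P_1/P_2$ is a nonconstant meromorphic function on $B$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm-HS}}

We use induction on $N$. If the base is a point or the map is generically finite, then $X$ is in class $\cC$ and we are done by (K1).

\medskip
\noindent\textbf{(Step 1: Reduction to two cases)}
By (K1), it suffices to prove that some manifold mapping onto $X$ is K\"ahler. Take the Stein factorization and a K\"ahler model of its base, and blow up $X$ and the base further. By (K3) and (K1), we obtain an HS fibration.

Suppose that $B$ has a nonconstant meromorphic function. Composing with it gives a map $X\dashrightarrow\mathbb P^1$, whose fibers are in class $\cC$ by Lemma \ref{lem-vertical}. We repeat the construction above for this map.

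If $B$ has no such function, Lemma \ref{lem-Poincare} gives a finite \'etale cover of $B^\circ$ that trivializes the monodromy on $H^1(F,\bR)$. Extend it to a finite cover of $B$, and resolve both this cover and the main component of the base change of $X$. By (K3), this gives a new HS fibration.

So we may assume that $\pi$ is an HS fibration with
\begin{equation}\label{eq-cases}
\dim B=1\qquad\text{or}\qquad I=H^1(F,\bR).
\end{equation}
By Lemma \ref{lem-vertical}, $D$ and all fibers $X_b$ are in class $\cC$.

\medskip
\noindent\textbf{(Step 2: The classes $u_{X_b}$ form a section of $R^2\pi_*\bR$)}
Over $B^\circ$ this is Proposition \ref{prop-flat}. Let $b\in\Delta$. The class $u_D$ extends to a neighborhood of $D$, and this neighborhood contains $X_U$ for a small polydisc $U$ around $b$. By functoriality, the extension restricts to $u_{X_{b'}}$ for $b'\in\Delta\cap U$. Its pull-back to a test family through $b$ restricts to $u_{W_0}$ on $W_0$. By Lemma \ref{lem-arc}, it restricts to $\alpha_{b'}$ for some $b'\in U^\circ$, and hence for all $b'\in U^\circ$ by flatness.

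\medskip
\noindent\textbf{(Step 3: This section comes from a class $u\in H^2(X,\bR)$)}
We adapt the Lefschetz argument of Blanchard and Deligne, which is used for submersions in \cite[Section 4]{Li23}. In the Leray spectral sequence of $\pi$, all differentials into the bottom row vanish, because $\pi^*$ is injective. So we need only show that
\[
d_2:H^0(B,R^2\pi_*\bR)\to H^2(B,R^1\pi_*\bR)
\]
is zero. Lift $I$ linearly to $H^1(X,\bR)$ by Lemma \ref{lem-H1}. The formula $x\mapsto(\xi\mapsto\pi_*(x\cup\xi\cup v^{n-1}))$ defines a morphism
\[
\phi:R\pi_*\bR_X\to I^*\otimes\bR_B[-1]
\]
in the derived category. The spectral sequence of the target has only one row. So the image of $d_2$ lies in the kernel of the induced map
\[
\phi_*:H^2(B,R^1\pi_*\bR)\to H^2(B,I^*).
\]

We claim that $\phi_*$ is injective in both cases of \eqref{eq-cases}. The pairing $\int_F\xi\,\xi'v^{n-1}$ on $H^1(F,\bR)$ is monodromy invariant. It is also nondegenerate, because $\int_Fi(a+\bar a)\wedge\bar a\wedge Q^{n-1}>0$ for every holomorphic $1$-form $a\ne0$, by \eqref{eq-pos}.

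If $\dim B=1$, then $H^2(B,R^1\pi_*\bR)=H^2_c(B^\circ,R^1\pi_*\bR)$ is the space of coinvariants of $H^1(F,\bR)$. The pairing identifies this space with $I^*=H^2(B,I^*)$, and the identification is $\phi_*$.

If $I=H^1(F,\bR)$, we show that $R^1\pi_*\bR\to I^*$ is an isomorphism of sheaves. Let $U$ be a small polydisc. The restriction of $H^1(X_U,\bR)$ to a smooth fiber is onto by Lemma \ref{lem-H1}. Suppose that $x$ lies in its kernel. Then $x|_{X_{U^\circ}}$ comes from $U^\circ$, so it equals the pull-back of $\operatorname{tr}x\in H^1(U,\bR)=0$. Since $H^1(X_U,\bR)\to H^1(X_{U^\circ},\bR)$ is injective, $x=0$. This proves the claim.

\medskip
\noindent\textbf{(Step 4: Forms near the singular fibers)}
Let $b\in\Delta$. Choose a composition of blow-ups $\mu:X^b\to X$, with centers over $b$, such that $Y=\mu^{-1}(X_b)$ is a simple normal crossing divisor. By (K3), $\mu^*v-\delta_b[E_b]$ contains an HS form, for some $\delta_b>0$ and some divisor $E_b$ supported on $Y$. The components of $Y$ are in class $\cC$, so they are K\"ahler by (K1). On each of them, $\mu^*u-\delta_b[E_b]$ is the $(1,1)$-component of this HS class. It is therefore a K\"ahler class, by (K2).

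Next we show that $\mu^*u$ maps to zero in $H^2(Y,\cO_Y)$. Take a test family $W$ through $b$. The morphism of mixed Hodge structures $H^2(X_b)\to H^2(W_0)$ sends $u_{X_b}$ to $u_{W_0}$, which lies in $F^1$ by Lemma \ref{lem-arc}. By strictness,
\[
u_{X_b}=u'+\zeta,\qquad u'\in F^1H^2(X_b),\qquad \zeta|_{W_0}=0 .
\]
The pull-back of $u'$ lies in $F^1H^2(Y)$, so it maps to zero in $H^2(Y,\cO_Y)$. Extend $\zeta$ to $X_U$ for a small polydisc $U$. It vanishes on $W_t$ for small $t$, so by Lemma \ref{lem-kernel} it maps to zero in $H^2(X_U,\cO_X)$. Its pull-back then maps to zero in $H^2(Y,\cO_Y)$ as well.

The divisor class $[E_b]$ also maps to zero there. By Lemma \ref{lem-local}(b), the class $\mu^*u-\delta_b[E_b]$ contains an $(\eps_N/2)$-K\"ahler form over some neighborhood $U_b$ of $b$. For $b\in B^\circ$ the same holds with no blow-up and $E_b=0$, by Lemma \ref{lem-local}(a).

\medskip
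\noindent\textbf{(Step 5: Completion of the proof)}
Cover $B$ by finitely many of the $U_{b_i}$, and remove from each $U_{b_i}$ the points $b_j$ with $j\ne i$. The blow-ups for the different $b_i$ have centers in disjoint fibers. So they can be performed together, giving $\tilde\mu:\tilde X\to X$. Over $U_{b_i}$, the class $\tilde\mu^*u-\sum_j\delta_{b_j}[E_{b_j}]$ is the class treated in Step 4. By Lemma \ref{lem-patch}, $\tilde X$ is K\"ahler. Hence $X$ is K\"ahler by (K1). \qed

\begin{proof}[Proof of Corollary \ref{cor-alg}]
Resolve the algebraic reduction of $X$ by blow-ups. The total space is HS by (K3), and the base is projective. The general fiber is an HS manifold of dimension at most $2$, so it is K\"ahler by (K1). Now apply Theorem \ref{thm-HS}.
\end{proof}

\medskip
\noindent\textbf{Problem:}
Can the smallness assumption in Theorem \ref{thm-gap} be removed? Every HS form on a compact manifold is $\eps$-K\"ahler for some $\eps$, so this is exactly the Streets--Tian conjecture. Our proof uses smallness twice: in Proposition \ref{prop-Hodge}, and in the volume inequality of Step 2 of the proof of Theorem \ref{thm-gap}. We do not know how to avoid either use. By Corollary \ref{cor-alg}, a counterexample in dimension three would have algebraic dimension zero.

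\begin{thebibliography}{999999}

\bibitem[Bin83]{Bin83} J. Bingener, On deformations of K\"ahler spaces I, Math. Z. \textbf{182} (1983), 505--535.

\bibitem[Bla56]{Bla56} A. Blanchard, Sur les vari\'et\'es analytiques complexes, Ann. Sci. \'Ecole Norm. Sup. \textbf{73} (1956), 157--202.

\bibitem[CC26]{CC26} K. Cao, S. Chen, The Streets--Tian conjecture on compact homogeneous quotients, arXiv:2610.25229.

\bibitem[Che26]{Che26} J. Chen, K\"ahler structure of the total space near a K\"ahler fiber, arXiv:2606.18643.

\bibitem[Chi14]{Chi14} I. Chiose, Obstructions to the existence of K\"ahler structures on compact complex manifolds, Proc. Amer. Math. Soc. \textbf{142} (2014), 3561--3568.

\bibitem[Chi16]{Chi16} I. Chiose, The K\"ahler rank of compact complex manifolds, J. Geom. Anal. \textbf{26} (2016), 603--615.

\bibitem[Del70]{Del70} P. Deligne, \'Equations diff\'erentielles \`a points singuliers r\'eguliers, Lecture Notes in Math. \textbf{163}, Springer, 1970.

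\bibitem[Del74]{Del74} P. Deligne, Th\'eorie de Hodge III, Publ. Math. IH\'ES \textbf{44} (1974), 5--77.

\bibitem[Dem92]{Dem92} J.-P. Demailly, Regularization of closed positive currents and intersection theory, J. Algebraic Geom. \textbf{1} (1992), 361--409.

\bibitem[DP04]{DP04} J.-P. Demailly, M. P\u aun, Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold, Ann. of Math. \textbf{159} (2004), 1247--1274.

\bibitem[DBJ74]{DBJ74} P. Du Bois, P. Jarraud, Une propri\'et\'e de commutation au changement de base des images directes sup\'erieures du faisceau structural, C. R. Acad. Sci. Paris \textbf{279} (1974), 745--747.

\bibitem[Fri83]{Fri83} R. Friedman, Global smoothings of varieties with normal crossings, Ann. of Math. \textbf{118} (1983), 75--114.

\bibitem[Fuj78]{Fuj78} A. Fujiki, Closedness of the Douady spaces of compact K\"ahler spaces, Publ. RIMS \textbf{14} (1978), 1--52.

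\bibitem[Fuj80]{Fuj80} A. Fujiki, Duality of mixed Hodge structures of algebraic varieties, Publ. RIMS \textbf{16} (1980), 635--667.

\bibitem[Hir75]{Hir75} H. Hironaka, Flattening theorem in complex-analytic geometry, Amer. J. Math. \textbf{97} (1975), 503--547.

\bibitem[KKMS]{KKMS} G. Kempf, F. Knudsen, D. Mumford, B. Saint-Donat, Toroidal embeddings I, Lecture Notes in Math. \textbf{339}, Springer, 1973.

\bibitem[KS60]{KS60} K. Kodaira, D. C. Spencer, On deformations of complex analytic structures III, Ann. of Math. \textbf{71} (1960), 43--76.

\bibitem[Kol95]{Kol95} J. Koll\'ar, Shafarevich maps and automorphic forms, Princeton University Press, 1995.

\bibitem[Lam99]{Lam99} A. Lamari, Courants k\"ahl\'eriens et surfaces compactes, Ann. Inst. Fourier \textbf{49} (1999), 263--285.

\bibitem[Li23]{Li23} C. Li, K\"ahler structures for holomorphic submersions, arXiv:2302.07220.

\bibitem[LiM24]{LiM24} M.-L. Li, The holomorphic limit of K\"ahler manifolds, arXiv:2409.19957.

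\bibitem[LZ09]{LZ09} T.-J. Li, W. Zhang, Comparing tamed and compatible symplectic cones and cohomological properties of almost complex manifolds, Comm. Anal. Geom. \textbf{17} (2009), 651--683.

\bibitem[LS26]{LS26} K. Liu, Y. Shen, Sections of Hodge bundles II: Deformation of $(p,p)$-classes and applications to K\"ahler geometry, arXiv:2602.13951.

\bibitem[Nak99]{Nak99} N. Nakayama, Compact K\"ahler manifolds whose universal covering spaces are biholomorphic to $\bC^n$, RIMS preprint 1230 (1999).

\bibitem[Pap15]{Pap15} G. Papayanov, Cohomological properties of Hermitian symplectic threefolds, arXiv:1506.07421.

\bibitem[PS08]{PS08} C. Peters, J. Steenbrink, Mixed Hodge structures, Springer, 2008.

\bibitem[Pop16]{Pop16} D. Popovici, Sufficient bigness criterion for differences of two nef classes, Math. Ann. \textbf{364} (2016), 649--655.

\bibitem[SV24]{SV24} A. Soldatenkov, M. Verbitsky, Hermitian-symplectic and K\"ahler structures on degenerate twistor deformations, arXiv:2407.07867.

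\bibitem[Ste76]{Ste76} J. Steenbrink, Limits of Hodge structures, Invent. Math. \textbf{31} (1976), 229--257.

\bibitem[ST10]{ST10} J. Streets, G. Tian, A parabolic flow of pluriclosed metrics, Int. Math. Res. Not. (2010), 3101--3133.

\bibitem[Thu76]{Thu76} W. Thurston, Some simple examples of symplectic manifolds, Proc. Amer. Math. Soc. \textbf{55} (1976), 467--468.

\bibitem[TW10]{TW10} V. Tosatti, B. Weinkove, The complex Monge--Amp\`ere equation on compact Hermitian manifolds, J. Amer. Math. Soc. \textbf{23} (2010), 1187--1195.

\end{thebibliography}
\end{document}
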